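\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}

\title[Gaps between values of generic ternary forms]{Gaps between the values of generic ternary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a positive definite quadratic form in three variables with randomly chosen coefficients. We show that, almost surely, the gaps between its consecutive values at integer points tend to zero. More precisely, every window of length $X^{-1/36+\epsilon}$ at a large height $X$ contains asymptotically the expected number of values. This answers the Davenport--Lewis question for almost all forms in dimensions three and four. The same method bounds the lattice point remainder of almost every ellipse of area $X$ by $O(X^{3/10+\epsilon})$.
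\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The gap problem}
Let
\[
Q(x)=\sum_{1\le i\le j\le d}q_{ij}x_ix_j
\]
be a positive definite real quadratic form, and let $0=\lambda_0<\lambda_1<\lambda_2<\cdots$ be its distinct values on $\Z^d$. Up to a constant factor, these are the eigenvalues of the Laplacian on a flat torus. We write
\[
\N(y)=\#\{n\in\Z^d: Q(n)\le y\},\qquad V(y)=\operatorname{vol}\{x\in\R^d:Q(x)\le y\}.
\]
Since $\N(y)\sim V(y)\asymp y^{d/2}$, a window of unit length at height $X$ contains about $X^{d/2-1}$ values on average, counted with multiplicity. This number tends to infinity exactly when $d\ge3$. The gap problem asks whether every short window then receives a value, that is, whether
\begin{equation}\tag{G}\label{G}
\lambda_{j+1}-\lambda_j\longrightarrow0\qquad\text{as }j\to\infty .
\end{equation}
Property \eqref{G} fails for multiples of integral forms, and for all forms in $d\le2$ variables. It is the counterpart, for definite forms, of the Oppenheim conjecture.

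The purpose of this paper is to prove \eqref{G} for almost every form in every dimension $d\ge3$. Throughout, \emph{almost every} and \emph{generic} refer to Lebesgue measure on the coefficients $(q_{ij})$.

\subsection{Background}
Davenport and Lewis \cite{DL} conjectured \eqref{G} for irrational forms in $d\ge5$ variables. Bentkus and G\"otze \cite{BG} proved this for $d\ge9$, and G\"otze \cite{Gotze} for $d\ge5$. Both proofs show that $\N(y)-V(y)=o(y^{d/2-1})$. No such estimate holds for $d=3$, where the remainder is not $o(y^{1/2})$. Even its conjectured size $O(y^{1/2+\epsilon})$ would not imply \eqref{G}. For an arbitrary ternary form, completing the square and choosing the variables greedily bounds the gaps near $X$ by $O(X^{1/8})$.

For almost every form, the theorems of Jarn\'ik \cite{Jarnik} (diagonal forms, $d\ge4$) and Schmidt \cite{Schmidt} give a remainder $O(y^{d/4+\epsilon})$. This yields \eqref{G} for $d\ge5$ and just misses it for $d=4$. For $d=3$ it only reaches windows of length $X^{1/4+\epsilon}$. Mean square estimates over families of forms were obtained in \cite{HIW,Kelmer}. Germain and Rydin Myerson \cite{GM} proved upper bounds for the number of lattice points in thin shells of generic forms. Kim, Marklof and Welsh \cite{KMW} recently determined the pair correlation of the spectrum of three-dimensional boxes, a statistic that does not detect isolated large gaps. To our knowledge, it was not known that the gaps of a generic ternary form stay bounded.

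In dimension two, the natural question is the size of the remainder itself, which is expected to be $O(y^{1/4+\epsilon})$. Huxley \cite{Huxley} obtained the exponent $131/416=0.3149\ldots$ for every ellipse, and Li and Yang \cite{LY} lowered it to $0.3144\ldots$ for the circle. We know of no better bound, valid at all large $y$, for almost every ellipse.

Our starting point is the treatment of generic forms by Buckmaster, Germain, Hani and Shatah \cite[Section 8]{BGHS}, which builds on work of Bourgain \cite{Bourgain}. In their derivation of the wave kinetic equation, they need the values of a form to be equidistributed in all windows of a very short length. They compare each window with a much longer one, for which an asymptotic formula is classical. They then show that the difference is small in $L^2$ of the coefficients, and apply the Borel--Cantelli lemma to all windows at once. We keep this scheme, but we must replace its $L^2$ estimate.

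\subsection{The difficulties of the problem}
Let $d=3$ and $X=R^2$. Three obstacles arise.

\begin{enumerate}[(a),leftmargin=*]
\item There are $R^2$ unit windows, and each should contain about $R$ values. The forms in \cite{BGHS} have at least six variables, and there a second moment is strong enough to exclude every bad window. Here a second moment falls short by a factor $R$. Even an optimal fourth moment is only borderline. We therefore work with the sixth moment.

\item A sixth moment in $Q$ involves six linear functionals $Q\mapsto Q(n_i)$ on a six-dimensional space. They become dependent whenever the points $n_i$ lie on a projective conic, and a direct computation would have to find cancellation near this locus. We avoid the computation. As a function of $Q$, the count has its spectrum on the cone $\{t\,x\otimes x\}$, so the decoupling theorem of Bourgain and Demeter \cite{BD} applies \emph{in the coefficients of the form}.

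\item Decoupling reduces matters to small caps on the ellipsoid. Caps of diameter $R^{1/4}$ lead again to a borderline estimate, while larger caps can contain many lattice points. We must show that crowded caps are rare.
\end{enumerate}

\subsection{The main result}
Sharper statements are given in Section \ref{general}. Their main consequence is the following.

\begin{theorem}\label{intro}
Let $d\ge3$. For almost every positive definite form $Q$ in $d$ variables and every $\epsilon>0$,
\[
\lambda_{j+1}-\lambda_j=O_{Q,\epsilon}\big(\lambda_j^{-\frac1{36}+\epsilon}\big).
\]
In particular \eqref{G} holds, and the gaps in the spectrum of almost every flat torus of dimension at least three tend to zero.
\end{theorem}

The proof has three components.

\begin{enumerate}[(1),leftmargin=*]
\item Section \ref{decoupling}: Decoupling in the coefficients. We expand $\N$ in dyadic frequencies and bound the $L^6$ norm of each term by the norms of its restrictions to caps. The use of such inequalities to control sums of thin plates tangent to a cone goes back to Wolff \cite{Wolff}. Decoupling has also been applied to the circle problem, within the Bombieri--Iwaniec method and in different variables; see \cite{LY}.

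\item Section \ref{uniform}: From moments to uniform bounds. This is the Borel--Cantelli step of \cite{Bourgain,BGHS}.

\item Section \ref{numbers}: Lattice points in caps. We show that, for caps of diameter almost $R^{1/3}$, the sixth moment of the number of lattice points obeys the same bound as the first moment. As in Jarn\'ik's classical work on convex curves, we exploit the fact that the points are in convex position.
\end{enumerate}
These are combined in Section \ref{proofs}.

\subsection{Notations}
We write $e(s)=e^{2\pi is}$ and $\widehat f(t)=\int f(s)e(-ts)\,ds$. The spectrum of a function is the support of its Fourier transform. We denote by $\det Q$ the determinant of the symmetric matrix of $Q$.

We fix a closed ball $\K$ in the space of coefficients, such that the concentric ball $\K'$ of twice the radius consists of positive definite forms. Countably many such balls cover the positive definite forms, so it suffices to treat almost every $Q\in\K$. Let $c_0>0$ be such that $Q(x)\ge c_0|x|^2$ for all $Q\in\K'$.

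The letter $R$ denotes a large power of $2$, and $Y=[R^2/2,8R^2]$. Constants $C$ and implicit constants may depend on $\K$ and on fixed cutoff functions. In statements about almost every $Q$ they may also depend on $Q$. We write $A\lesssim R^{r^+}B$ if $A\lesssim_\epsilon R^{r+\epsilon}B$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O(R^{-A})$ for every $A$.

\section{The general results}\label{general}

\subsection{Ternary forms}
\begin{theorem}\label{ternary}
For almost every positive definite ternary form $Q$ and every $\epsilon>0$,
\[
\#\{n\in\Z^3: X<Q(n)\le X+\Delta\}=\frac{2\pi}{\sqrt{\det Q}}\,\Delta X^{\frac12}+O_{Q,\epsilon}\big(X^{\frac12-\frac1{36}+\epsilon}\big),
\]
uniformly for $X\ge1$ and $0<\Delta\le1$.
\end{theorem}

For $\Delta=X^{-1/36+2\epsilon}$ the main term dominates, which gives Theorem \ref{intro} for $d=3$. If $d\ge4$, the values of $Q$ include those of its restriction to the first three variables. By Fubini's theorem, Theorem \ref{ternary} applies to this restriction for almost every $Q$. Thus Theorem \ref{intro} follows in all dimensions.

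\subsection{Binary forms}
\begin{theorem}\label{binary}
For almost every positive definite binary form $Q$ and every $\epsilon>0$,
\[
\#\{n\in\Z^2:Q(n)\le X\}=\frac{\pi X}{\sqrt{\det Q}}+O_{Q,\epsilon}\big(X^{\frac3{10}+\epsilon}\big),\qquad X\ge1 .
\]
\end{theorem}

\begin{remark}
The exponents are not expected to be sharp. A Poisson model predicts gaps $O(X^{-1/2+\epsilon})$ for ternary forms, and the exponent in Theorem \ref{binary} should be $1/4$. The proofs average over off-diagonal coefficients, so they say nothing about diagonal forms or about any specified form.
\end{remark}

\section{Formal derivation of the exponent}\label{formal}

This section explains the choice of parameters for $d=3$. It is heuristic and is not used in the proofs.

\underline{Step 1: the order of the moment.} Let $E(Q)$ be the number of values of $Q$ in a given unit window at height $R^2$, minus its expected value. If the window is empty, then $|E|\asymp R$. With square root cancellation, $\int|E|^{2k}\,dQ\approx R^k$, so the window is empty with probability at most $R^{-k}$. Summing over $R^2$ windows requires $k>2$. For $k=3$, any bound $\int|E|^6\,dQ\le R^{4-\eta}$ with $\eta>0$ will do.

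\underline{Step 2: the size of the caps.} Cut the ellipsoid into $(R/L)^2$ caps of diameter $L$. Within the window, a cap holds $L^2/R$ lattice points on average. If it rarely holds more than one, the sixth moment of its count is also $L^2/R$. Square root cancellation between the caps then gives
\[
\int|E|^6\,dQ\lesssim\Big(\frac RL\Big)^6\frac{L^2}R=\frac{R^5}{L^4}.
\]

\underline{Conclusion.} We need $L$ to exceed $R^{1/4}$ by a power of $R$. Our cap estimate allows $L$ almost as large as $R^{1/3}$. The largest error over all windows should then be $(R^2\cdot R^5/L^4)^{1/6}=R^{17/18}$, which is the error term of Theorem \ref{ternary}.

\section{Decoupling: bounding the terms in the expansion}\label{decoupling}

In this section $d\in\{2,3\}$.

\subsection{Expansion of the counting function}
Fix a real even Schwartz function $\phi$ with $\widehat\phi=1$ on $[-1,1]$ and spectrum in $[-2,2]$. Put
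\[
\phi_D=D^{-1}\phi(\cdot/D),\qquad \N_D=\N*\phi_D .
\]
Call a Schwartz function $\varphi$ \emph{admissible} if its spectrum lies in $\{\frac12\le|t|\le2\}$, and define
\[
E_{D,\varphi}(y,Q)=\sum_{n\in\Z^d}\varphi\Big(\frac{y-Q(n)}D\Big).
\]
The derivative of an admissible function is admissible, and
\begin{equation}\label{derivative}
D\,\partial_yE_{D,\varphi}=E_{D,\varphi'} .
\end{equation}
The function $\varphi_0(s)=\int_{s/2}^s\phi$ is admissible, since $\widehat{\varphi_0'}(t)=\widehat\phi(t)-\widehat\phi(2t)$. Moreover $\N_D-\N_{2D}=E_{D,\varphi_0}$. Hence, for powers of two $D_1<D_0$,
\begin{equation}\label{expansion}
\N_{D_1}=\N_{D_0}+\sum_{D_1\le D<D_0}E_{D,\varphi_0},
\end{equation}
where $D$ runs over powers of two. The next lemma recovers $\N$ from $\N_{D_1}$.

\begin{lemma}\label{unsmooth}
Let $\epsilon>0$, $D\ge R^{-1}$ and $R^\epsilon D\le h\le R$. For $Q\in\K$ and $X\in[R^2,5R^2]$, there is $X^*\in[X-h,X+h]$ such that $\N(X)=\N_D(X^*)+O_\epsilon(1)$.
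\end{lemma}

\begin{proof}
Let $\sigma$ be a smooth probability density supported in $[0,1]$, and let $\sigma_h=h^{-1}\sigma(\cdot/h)$. Since $\N$ is nondecreasing,
\[
\N*\sigma_h(X)\le\N(X)\le\N*\sigma_h(X+h).
\]
We have $\sigma_h-\sigma_h*\phi_D=h^{-1}g(\cdot/h)$, where $\widehat g(t)=\widehat\sigma(t)\big(1-\widehat\phi(tD/h)\big)$. This vanishes for $|t|\le R^\epsilon$, so every Schwartz seminorm of $g$ is negligible. As $\N(y)\lesssim(1+|y|)^{d/2}$, we may replace $\N$ by $\N_D$ in the two outer terms at a negligible cost. Thus, up to $O(1)$, the number $\N(X)$ lies between the minimum and the maximum of $\N_D$ on $[X-h,X+h]$. The intermediate value theorem concludes the proof.
\end{proof}

\subsection{Localization to tubes}\label{tubes}
Choose $a_1,\dots,a_d\in C_c^\infty(\R^d)$ with $a_i$ supported away from $\{x_i=0\}$. We require that $\sum_ia_i(x)=1$ whenever $\frac14\le Q(x)\le16$ for some $Q\in\K$. If $y\in Y$, $Q\in\K$ and $D\le R^{3/2}$, inserting the factor $\sum_ia_i(n/R)$ changes $E_{D,\varphi}$ by a negligible amount. A permutation of the variables only replaces $\K$ by another ball of the same kind. Therefore, in order to bound $E_{D,\varphi}$, it is enough to bound
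\[
\widetilde E_{D,\varphi}(y,Q)=\sum_{n\in\Z^d}a_d\Big(\frac nR\Big)\varphi\Big(\frac{y-Q(n)}D\Big).
\]

For $0<\theta\le2$ and $k\in\Z^{d-1}$ with $|k|\le C/\theta$, define the tube
\[
\T_k(\theta)=\Big\{x\in\R^d:\ C^{-1}R\le|x_d|\le CR,\quad \Big|\frac{x_i}{x_d}-\theta k_i\Big|\le C\theta\ \text{ for }i<d\Big\}.
\]
Take $b\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}b(\cdot-l)=1$, and set
\begin{equation}\label{chi}
\chi_k(x)=a_d\Big(\frac xR\Big)\prod_{i<d}b\Big(\frac{x_i}{\theta x_d}-k_i\Big).
\end{equation}
Then $\sum_k\chi_k=a_d(\cdot/R)$, the function $\chi_k$ is supported in $\T_k(\theta)$, and $|\partial^\alpha\chi_k|\lesssim_\alpha(\theta R)^{-|\alpha|}$.

\subsection{Decoupling in the coefficients}
We use the decoupling theorem for the cone in $\R^3$. The following standard form is obtained from \cite[Theorem 1.2]{BD} by a linear change of variables and a splitting into $O(1)$ pieces.

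\begin{theorem}[Bourgain--Demeter]\label{BDthm}
Fix $C\ge1$ and let $0<\theta\le1$. For integers $|l|\le C/\theta$, let $f_l$ be a Schwartz function on $\R^3$ with spectrum in the $C\theta^2$-neighborhood of
\[
\{t(1,u,u^2):\ C^{-1}\le|t|\le C,\ |u-l\theta|\le C\theta\}.
\]
Then, for every $\epsilon>0$,
\[
\Big\|\sum_lf_l\Big\|_{L^6}\lesssim_{\epsilon,C}\theta^{-\epsilon}\Big(\sum_l\|f_l\|_{L^6}^2\Big)^{1/2}.
\]
\end{theorem}

\begin{proposition}\label{dec}
Let $\varphi$ be admissible, $y\in\R$, $R^{-1}\le D\le R^{3/2}$ and $D^{1/2}/R\le\theta\le2$. For each $k$, let $\nu_k$ be a complex measure on $\T_k(\theta)$ of total variation at most $R^{10}$, and put
\[
F_k(Q)=\int\varphi\Big(\frac{y-Q(x)}D\Big)\,d\nu_k(x).
\]
Then
\[
\Big\|\sum_kF_k\Big\|_{L^6(\K)}\lesssim R^{0^+}\theta^{-\frac{d-1}2}\max_k\|F_k\|_{L^6(\K')}+1 .
\]
\end{proposition}

\begin{proof}
The function $F_k$ is defined for all coefficient vectors $(q_{ij})$, and is bounded by $O(R^{10})$. By Fourier inversion,
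\[
F_k(Q)=\iint\widehat\varphi(t)\,e\Big(\frac{ty}D\Big)\,e\Big(-\frac tD\sum_{i\le j}q_{ij}x_ix_j\Big)\,dt\,d\nu_k(x).
\]
Its spectrum therefore consists of points $-\frac tD(x_ix_j)_{i\le j}$ with $\frac12\le|t|\le2$ and $x\in\T_k(\theta)$.

Fix $\epsilon>0$ and a smooth function $\omega$ with $\mathbf 1_\K\le\omega\le\mathbf 1_{\K'}$. Truncating $\widehat\omega$ smoothly, we find a Schwartz function $\omega_1$ with spectrum in the ball of radius $R^{2\epsilon}$, such that $\|\omega-\omega_1\|_{L^6}$ is negligible. Put $f_k=\omega_1F_k$. It suffices to show that
\begin{equation}\label{goal}
\Big\|\sum_kf_k\Big\|_{L^6}\lesssim R^{C\epsilon}\theta^{-\frac{d-1}2}\max_k\|f_k\|_{L^6}.
\end{equation}

Fix $i<d$ and freeze all coefficients except $(q_{dd},q_{id},q_{ii})$. In these three variables, the spectrum of $f_k$ lies within $R^{2\epsilon}$ of the points
\[
-\frac{tx_d^2}D\,(1,u,u^2),\qquad u=\frac{x_i}{x_d},\qquad |u-\theta k_i|\le C\theta .
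\]
Here $|tx_d^2/D|\asymp R^2/D$. After a dilation by this factor, the neighborhood has thickness $R^{2\epsilon}D/R^2\le\theta_1^2$, where $\theta_1=\lceil R^\epsilon\rceil\theta$.

Now let $g_l$ be any sum of functions $f_k$ with $k_i=l$. Group the indices $l$ into blocks of $\lceil R^\epsilon\rceil$ consecutive integers, and apply Theorem \ref{BDthm} at scale $\theta_1$ to the sums over the blocks. (If $\theta_1>1$, there are $O(1)$ blocks and the triangle inequality suffices.) Integrate over the frozen variables using Minkowski's inequality, and use the triangle inequality inside each block. This gives
\[
\Big\|\sum_lg_l\Big\|_{L^6}\lesssim R^{C\epsilon}\theta^{-1/2}\max_l\|g_l\|_{L^6}.
\]
Applying this successively for $i=1,\dots,d-1$ proves \eqref{goal}.
\end{proof}

\section{Uniform bounds through averaging}\label{uniform}

A bound for one window, on average over $Q$, gives a bound for all windows and almost every $Q$.

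\begin{lemma}\label{BC}
For each $R$, let $\mathcal D_R$ be a set of powers of two in $[R^{-1},R^{3/2}]$. Suppose that, for every admissible $\varphi$,
\[
\sup_{y\in Y}\|E_{D,\varphi}(y,\cdot)\|_{L^6(\K)}\lesssim_\varphi R^{0^+}B(R,D),\qquad D\in\mathcal D_R .
\]
Then, for each admissible $\varphi$ and almost every $Q\in\K$,
\[
\sup_{y\in Y}|E_{D,\varphi}(y,Q)|\lesssim R^{0^+}\Big(\frac{R^2}D\Big)^{1/6}B(R,D)\qquad\text{for all }R\text{ and all }D\in\mathcal D_R .
\]
\end{lemma}

\begin{proof}
Split $Y$ into intervals of length comparable to $D$. The Sobolev inequality on each interval and \eqref{derivative} give
\[
\sup_{y\in Y}|E_{D,\varphi}|^6\lesssim\frac1D\int_Y\big(|E_{D,\varphi}|^6+|E_{D,\varphi'}|^6\big)\,dy .
\]
The integral of the right-hand side over $\K$ is $\lesssim_\epsilon R^\epsilon(R^2/D)B^6$. By Chebyshev's inequality, the set of $Q\in\K$ for which the supremum exceeds $R^\epsilon(R^2/D)^{1/6}B$ has measure $O(R^{-5\epsilon})$. There are $O(\log R)$ values of $D$, and $R$ runs over powers of two, so these measures are summable. Apply the Borel--Cantelli lemma, and let $\epsilon$ run through a sequence tending to zero.
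\end{proof}

\section{Proof of the main theorems}\label{proofs}

We use Proposition \ref{cap} and Lemma \ref{dual}, which are proved independently in Section \ref{numbers}. We may assume that $X$ is large, and we choose $R$ so that $R^2\le X<4R^2$.

\subsection{Proof of Theorem \ref{ternary}}
Let $d=3$, and set
\[
L=\frac{R^{1/3}}{\log R},\qquad\theta=\frac LR,\qquad D_1=\frac1R .
\]
Let $D_0$ be the power of two in $(L^2/2,L^2]$.

\begin{enumerate}[1),leftmargin=*]
\item \emph{One cap.} Let $D_1\le D<D_0$ and let $\varphi$ be admissible. With $\chi_k$ as in \eqref{chi}, write $\widetilde E_{D,\varphi}=\sum_kF_k$, where
\[
F_k(Q)=\sum_{n\in\Z^3}\chi_k(n)\,\varphi\Big(\frac{y-Q(n)}D\Big).
\]
Put $\delta=\min(D,c_0/4)$. In the notation of Proposition \ref{cap},
\[
|F_k(Q)|\lesssim\sum_{l\in\Z}\Big(1+\frac{|l|\delta}D\Big)^{-2}N_k(y+l\delta,\delta;Q).
\]
The weights have sum $O(D/\delta)$. Hence that proposition gives
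\[
\|F_k\|_{L^6(\K')}\lesssim\frac D\delta\Big(\frac{\delta L^2}R\Big)^{1/6}\lesssim\Big(\frac{L^2}R\Big)^{1/6}\max(D^{1/6},D).
\]

\item \emph{Decoupling.} Since $D\le L^2=\theta^2R^2$, Proposition \ref{dec} applies with $\nu_k=\sum_n\chi_k(n)\delta_n$. Together with Section \ref{tubes}, it gives for $y\in Y$
\[
\|E_{D,\varphi}(y,\cdot)\|_{L^6(\K)}\lesssim R^{0^+}\frac RL\Big(\frac{L^2}R\Big)^{1/6}\max(D^{1/6},D)\lesssim R^{\frac{11}{18}^+}\max(D^{1/6},D).
\]

\item \emph{Excluding exceptional forms.} By Lemma \ref{BC}, almost every $Q\in\K$ satisfies
\[
\sup_{y\in Y}|E_{D,\varphi}(y,Q)|\lesssim R^{\frac{17}{18}^+}\max(1,D^{5/6}),\qquad D_1\le D<D_0,
\]
for both $\varphi=\varphi_0$ and $\varphi=\varphi_0'$. Fix such a form, and let $y_1,y_2\in[X-1,X+2]$. We claim that
\begin{equation}\label{increment}
|E_{D,\varphi_0}(y_2,Q)-E_{D,\varphi_0}(y_1,Q)|\lesssim R^{\frac{17}{18}^+},\qquad D_1\le D<D_0 .
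\end{equation}
For $D\le1$, bound the two terms separately. For $D>1$, use the mean value theorem and \eqref{derivative}.

\item \emph{The coarse scale.} Landau's theorem \cite{Landau} states that $\N(y)-V(y)=O(1+|y|^{3/4})$ for every positive definite ternary form. Therefore, for $y\in Y$,
\[
\big|(\N-V)*\phi_{D_0}'(y)\big|\lesssim R^{3/2}/D_0\lesssim R^{\frac56^+}.
\]
Also $V'(y)=2\pi\sqrt{\max(y,0)}/\sqrt{\det Q}$, so $|V'(s)-V'(X)|\lesssim|s-X|/R$ for all real $s$. It follows that $V'*\phi_{D_0}(y)=V'(X)+O(D_0/R)$ for $|y-X|\le2$. Thus
\begin{equation}\label{coarse}
\N_{D_0}(y_2)-\N_{D_0}(y_1)=(y_2-y_1)V'(X)+O\big(R^{\frac56^+}\big).
\end{equation}

\item \emph{Removing the smoothing.} Apply Lemma \ref{unsmooth} at $X$ and at $X+\Delta$, with $D=D_1$ and $h=R^{-1/2}$. We obtain $y_1,y_2\in[X-1,X+2]$ with $y_2-y_1=\Delta+O(R^{-1/2})$ and
\[
\N(X+\Delta)-\N(X)=\N_{D_1}(y_2)-\N_{D_1}(y_1)+O(1).
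\]
By \eqref{expansion}, \eqref{increment} and \eqref{coarse}, this equals $\Delta V'(X)+O(R^{\frac{17}{18}^+})$. Since $R^{17/18}\le X^{\frac12-\frac1{36}}$, the theorem follows. \qed
\end{enumerate}

\subsection{Proof of Theorem \ref{binary}}
Let $d=2$. For $1\le D\le R^{3/2}$ we use the quantities $M=R/D$, $\theta_0=D^{1/2}/R$ and $I_k(m)$ of Lemma \ref{dual}. Fix a small $\epsilon>0$.

\begin{enumerate}[1),leftmargin=*]
\item \emph{Low frequencies.} Let $\M=\{m\in\Z^2:C^{-1}M\le|m|\le CM\}$, with $C$ as in Lemma \ref{dual}. By Poisson summation and that lemma, up to a negligible error,
\[
\widetilde E_{D,\varphi}=\sum_{m\in\M}\sum_kI_k(m),\qquad Q\in\K' .
\]
Each $m$ is resonant with $O(R^\epsilon)$ indices $k$, and $\#\M\lesssim M^2$. Hence, for every $Q\in\K$,
\begin{equation}\label{low}
\sup_{y\in Y}|E_{D,\varphi}|\lesssim R^{0^+}\theta_0DM^2=R^{1^+}D^{-1/2}.
\end{equation}

\item \emph{Decoupling.} Let $R^{3/5}\le D\le R^{4/5}$. For each power of two $1\le j\le CM$, let $\M_j$ be the set of $m\in\M$ with $j\le\gcd(m_1,m_2)<2j$. Choose an integer multiple $\theta\le2$ of $\theta_0$ with
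\[
\theta\asymp\theta_0+(j/M)^2 .
\]
Group the indices $k$ into blocks $\mathcal B_l$ of $\theta/\theta_0$ consecutive integers, and put
\[
F_l=\sum_{k\in\mathcal B_l}\sum_{m\in\M_j}I_k(m).
\]
This has the form required in Proposition \ref{dec}. The corresponding measure has density $\sum_{k\in\mathcal B_l}\sum_{m\in\M_j}\chi_k(x)e(-m\cdot x)$, and is supported in $\T_l(\theta)$.

Fix $Q\in\K'$. The vectors $m$ that are resonant with some $k\in\mathcal B_l$ make an angle $O(R^\epsilon\theta)$ with a fixed line. Each $m\in\M_j$ is one of at most $j$ positive multiples of a primitive vector of length $O(M/j)$. Two such primitive vectors, if not parallel, make an angle $\gtrsim(j/M)^2$. So $O(R^\epsilon\theta M^2/j)$ vectors $m$ contribute, each for $O(R^\epsilon)$ indices $k$. Up to a negligible error, we get
\[
|F_l(Q)|\lesssim R^{2\epsilon}\,\theta_0D\,\theta M^2/j .
\]
Proposition \ref{dec} now bounds $\|\sum_lF_l\|_{L^6(\K)}$ by
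\[
R^{0^+}\theta_0D\,\theta^{1/2}M^2/j+1\lesssim R^{0^+}\theta_0D\big(M+M^2\theta_0^{1/2}\big).
\]
Summing over $j$ and inserting the values of $M$ and $\theta_0$, we find
\[
\sup_{y\in Y}\|E_{D,\varphi}(y,\cdot)\|_{L^6(\K)}\lesssim R^{0^+}\big(D^{1/2}+R^{1/2}D^{-1/4}\big).
\]

\item \emph{Excluding exceptional forms.} By Lemma \ref{BC}, for almost every $Q\in\K$ and all powers of two $R^{3/5}\le D\le R^{4/5}$,
\[
\sup_{y\in Y}|E_{D,\varphi_0}|\lesssim R^{0^+}\big(R^{1/3}D^{1/3}+R^{5/6}D^{-5/12}\big)\lesssim R^{\frac35^+}.
\]
By \eqref{low}, the same final bound holds for $R^{4/5}\le D\le R^{3/2}$.

\item \emph{The coarse scale.} Let $D_0$ be the power of two in $(R^{3/2}/2,R^{3/2}]$, and let $y\in Y$. Then $\N_{D_0}(y)=\sum_nG(n)$, where
\[
G(x)=\int_{-\infty}^{(y-Q(x))/D_0}\phi(s)\,ds .
\]
The derivatives of $G$ of order $r$ have $L^1$ norm $O(R^{2-r/2})$. By Poisson summation, $\N_{D_0}(y)$ differs negligibly from $\int G=V*\phi_{D_0}(y)$. Since $V$ is linear on $[0,\infty)$ and $\phi$ is even, this differs negligibly from $V(y)$.

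\item \emph{Removing the smoothing.} Let $D_1$ be the power of two in $[R^{3/5},2R^{3/5})$. By \eqref{expansion} and the two previous steps, $\N_{D_1}(y)=V(y)+O(R^{\frac35^+})$ on $Y$. Lemma \ref{unsmooth} with $h=R^\epsilon D_1$ gives $\N(X)=V(X)+O(R^{3/5+\epsilon})$, which proves the theorem. \qed
\end{enumerate}

\section{Number theoretic results}\label{numbers}

\subsection{Lattice points in a cap}
We need the following theorem of Andrews \cite{Andrews}, for $r=2$ and $r=3$.

\begin{theorem}[Andrews]\label{andrews}
A convex polytope in $\R^r$ with vertices in $\Z^r$ and volume $v>0$ has $O_r\big(v^{\frac{r-1}{r+1}}\big)$ vertices.
\end{theorem}

\begin{proposition}\label{cap}
Let $d=3$, $L=R^{1/3}/\log R$ and $\theta=L/R$. For $y\in\R$ and $0<\delta\le c_0/4$, put
\[
N_k(y,\delta;Q)=\#\{n\in\Z^3\cap\T_k(\theta):|Q(n)-y|\le\delta\}.
\]
Then, uniformly in $k$, $y$ and $\delta$,
\[
\int_{\K'}N_k(y,\delta;Q)^6\,dQ\lesssim\frac{\delta L^2}R .
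\]
\end{proposition}

\begin{proof}
By the symmetry $n\mapsto-n$, we may restrict to the half $\T$ of the tube on which $x_3>0$. Let $S(Q)$ be the set of points of $\T$ that are counted, and put
\[
N=\#S(Q),\qquad w=\delta L^2/R .
\]
Note that $\T$ contains $O(RL^2)$ lattice points.

\underline{Step 1: the first moment.} For $n\in\T$, the coefficient of $q_{33}$ in $Q(n)$ is $n_3^2\asymp R^2$. So $n$ belongs to $S(Q)$ for a set of forms $Q\in\K'$ of measure $O(\delta/R^2)$. Summing over $n$,
\begin{equation}\label{first}
\int_{\K'}N\,dQ\lesssim w .
\end{equation}

\underline{Step 2: convex position.} Let $Q\in\K'$, and let $n$ and $n+h$ be distinct points of $S(Q)$. Every $x\in\T$ can be written as $x=x_3(\xi+O(\theta))$ with $\xi=(\theta k_1,\theta k_2,1)$. Hence $Q(x)=x_3^2Q(\xi)(1+O(\theta))$. Comparing this for $x=n$ and $x=n+h$ gives $|h_3|\lesssim\theta R$, and then
\[
|h|\lesssim L .
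\]
Put $g=\nabla Q(n)$, so that $|g|\asymp R$ and $g\cdot n=2Q(n)\asymp R^2$. From the identity $g\cdot h=Q(n+h)-Q(n)-Q(h)$ we obtain
\begin{equation}\label{slab}
-CL^2\le g\cdot h\le2\delta-c_0<0 .
\end{equation}
Thus the functional $x\mapsto g\cdot x$ attains its maximum on $S(Q)$ only at $n$. Since $n$ was arbitrary, every point of $S(Q)$ is a vertex of the convex hull of $S(Q)$.

By \eqref{slab}, this hull has diameter $O(L)$ and lies in a slab of thickness $O(L^2/R)$. If it is three-dimensional, Theorem \ref{andrews} gives $N\lesssim(L^4/R)^{1/2}\le L^{2/3}$. If it is two-dimensional, it is a polygon of area $O(L^2)$ in a planar lattice of covolume at least one, so again $N\lesssim L^{2/3}$. Otherwise $N\le2$. In all cases,
\begin{equation}\label{max}
N\lesssim L^{2/3}.
\end{equation}

\underline{Step 3: triples.} Suppose that $n$, $n+h$, $n+h'$ are distinct and belong to $S(Q)$ for at least one $Q\in\K'$. They are not collinear, so $v=h\times h'$ is a nonzero integer vector. With $g=\nabla Q(n)$ for this form, \eqref{slab} gives
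\[
|g\times v|=|(g\cdot h')h-(g\cdot h)h'|\lesssim L^3 .
\]
Since $|g||v|\gtrsim R$ and $L^3=o(R)$, it follows that $v/|v|=\pm g/|g|+o(1)$. As $g\cdot n\asymp|g||n|$, we deduce
\begin{equation}\label{det}
|\det(n,n+h,n+h')|=|n\cdot v|\gtrsim R\,|h\times h'| .
\end{equation}
This conclusion no longer involves $Q$.

Next, observe that
\[
Q(x)=x_3(q_{13}x_1+q_{23}x_2+q_{33}x_3)+(\text{terms free of }q_{13},q_{23},q_{33}).
\]
So the affine map
\[
(q_{13},q_{23},q_{33})\longmapsto\big(Q(n),Q(n+h),Q(n+h')\big)
\]
has Jacobian $n_3(n_3+h_3)(n_3+h_3')\det(n,n+h,n+h')$. By \eqref{det}, this is $\gtrsim R^4|h\times h'|$ in absolute value. Hence the triple lies in $S(Q)$ for a set of forms $Q\in\K'$ of measure
\[
O\Big(\frac{\delta^3}{R^4|h\times h'|}\Big).
\]

To sum over triples, fix $h\ne0$. The number of lattice points $|h'|\le CL$ within distance $r\ge1$ of the line $\R h$ is $O(Lr^2)$. Those at distance less than one contribute $O(L)$ to $\sum|h\times h'|^{-1}$, because $|h\times h'|\ge1$. A dyadic decomposition in the distance shows that the others contribute $O(L^2/|h|)$. Summing over $0<|h|\le CL$, we get
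\[
\sum_{\substack{|h|,|h'|\le CL\\ h\times h'\ne0}}\frac1{|h\times h'|}\lesssim L^4 .
\]
Consequently,
\begin{equation}\label{third}
\int_{\K'}N(N-1)(N-2)\,dQ\lesssim RL^2\cdot\frac{\delta^3}{R^4}\cdot L^4=w^3 .
\end{equation}

\underline{Step 4: conclusion.} If $N\le2$, then $N^6\le32N$. If $N\ge3$, then \eqref{max} gives $N^6\lesssim L^2N(N-1)(N-2)$. By \eqref{first} and \eqref{third},
\[
\int_{\K'}N^6\,dQ\lesssim w+L^2w^3=w\Big(1+\frac{\delta^2L^6}{R^2}\Big)\lesssim w .\qedhere
\]
\end{proof}

\subsection{The Fourier transform of a planar cap}
\begin{lemma}\label{dual}
Let $d=2$, $1\le D\le R^{3/2}$, $M=R/D$ and $\theta_0=D^{1/2}/R$. Let $\chi_k$ be given by \eqref{chi} with $\theta=\theta_0$. For admissible $\varphi$, $y\in Y$ and $m\in\Z^2$, put
\[
I_k(m)=\int_{\R^2}\chi_k(x)\,\varphi\Big(\frac{y-Q(x)}D\Big)e(-m\cdot x)\,dx .
\]
Fix $0<\epsilon<\frac18$ and a sufficiently large constant $C$. Say that $m$ is \emph{resonant} with $k$ if $C^{-1}M\le|m|\le CM$ and the line $\R m$ makes an angle at most $CR^\epsilon\theta_0$ with the line $\R\,\nabla Q(\theta_0k,1)$. Then the following hold uniformly for $Q\in\K'$.
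\begin{enumerate}[(i)]
\item $|I_k(m)|\lesssim\theta_0D$.
\item Each $m$ is resonant with $O(R^\epsilon)$ indices $k$.
\item The sum of $|I_k(m)|$ over all non-resonant pairs $(k,m)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=s(u,1)$, so that $dx=|s|\,ds\,du$ and $Q(x)=s^2Q(u,1)$. The variable $u$ ranges over an interval of length $2\theta_0$, and
\[
\int\Big|\varphi\Big(\frac{y-s^2Q(u,1)}D\Big)\Big|\,|s|\,ds\lesssim D .
\]
This proves (i).

The map $\nabla Q$ is linear and uniformly invertible. Hence the lines attached to $k$ and $k'$ make an angle $\gtrsim\theta_0|k-k'|$, which proves (ii).

For (iii), write
\[
I_k(m)=\int\widehat\varphi(t)\,e\Big(\frac{ty}D\Big)\int\chi_k(x)\,e\Big(-\frac{tQ(x)}D-m\cdot x\Big)\,dx\,dt .
\]
Let $\rho$ be the distance from $m$ to the set
\[
\Sigma_k=\Big\{-\frac tD\nabla Q(x):\ \tfrac12\le|t|\le2,\ x\in\operatorname{supp}\chi_k\Big\}.
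\]
Substitute $x=D^{1/2}z$, and note that $D^{1/2}=\theta_0R$. In the variable $z$, the amplitude has bounded derivatives of all orders. The phase is quadratic with bounded Hessian, and its gradient has length at least $D^{1/2}\rho$ on the support of the amplitude. Repeated integration by parts gives, when $D^{1/2}\rho\ge1$,
\begin{equation}\label{ibp}
|I_k(m)|\lesssim_AR^2(D^{1/2}\rho)^{-A}\qquad\text{for every }A .
\end{equation}

The points of $\Sigma_k$ have length $\asymp M$, and make an angle $O(\theta_0)$ with the line $\R\,\nabla Q(\theta_0k,1)$. Moreover $D^{-1/2}=M\theta_0$ and $R^\epsilon\theta_0\le R^{-1/8}$. So any $m$ with $D^{1/2}\rho\le R^\epsilon$ is resonant with $k$. For non-resonant pairs we therefore have $D^{1/2}\rho>R^\epsilon$. If in addition $|m|\ge CR$, then $D^{1/2}\rho\gtrsim|m|$. Summing \eqref{ibp} over $m$ and over the $O(R)$ indices $k$ proves (iii).
\end{proof}

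\end{document}
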